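\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mV}{\mathbb{V}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
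\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Transversality and maximal rank for general infinitesimal variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an algebraic family of smooth projective varieties, one would like to know how degenerate the derivative of its period map can be. We prove a transversality theorem that holds in every weight and for every monodromy group. At a general point, the conormal space of the period image meets each orbit of the natural symmetry group in the expected codimension, if it meets it at all. We deduce maximal rank theorems that depend only on the monodromy and the number of moduli. For Calabi--Yau threefolds, the general Yukawa cubic is nonsingular unless the variation is Hermitian. Moreover, a general deformation satisfies hard Lefschetz unless the cubic vanishes identically.
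\end{abstract}
\maketitle

\section{Introduction}

Let $\mV$ be a polarized integral variation of Hodge structure of weight $n$ on a smooth irreducible quasi-projective complex variety $B$. The main example is the primitive cohomology of a smooth projective family. Write $H=\bigoplus H^{p,q}$ for the complex fibre over a point $b\in B$, and $Q$ for the polarization. A tangent vector $v\in T_{B,b}$ acts on $H$ through the Higgs field
$$\theta_v\colon H^{p,q}\longrightarrow H^{p-1,q+1},$$
which in the geometric case is the cup product with the Kodaira--Spencer class of $v$. The infinitesimal variation of Hodge structure (IVHS) at $b$ is the space of commuting operators
$$T_b:=\{\theta_v\mid v\in T_{B,b}\}\subseteq\End(H).$$
Its dimension at a general point is the dimension of the period image. We denote it by $d$ and call it the \emph{number of moduli}.

A basic question is whether a general element of $T_b$ has maximal rank. Favale and Pirola \cite{FP} proved this for smooth plane curves. Gonz\'alez-Alonso and Torelli \cite{GT} proved it for ample curves in $\mP^1\times\mP^1$, and conjectured it for sufficiently ample curves in any surface. Both proofs rest on an upper bound for the dimension of the set of decomposable tensors annihilated by $T_b$. The bound comes from Jacobian rings and the uniform position theorem, and so it depends on the surface.

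In this paper we show that, at a general point of $B$, such bounds are instances of a general law. It applies to every variation of Hodge structure and to tensors of every type.

To state it, let $G$ be the identity component of the Zariski closure of the monodromy group, and let $\fg\subseteq\End(H)$ be its complex Lie algebra. This algebra is semisimple, defined over $\mQ$, and graded: $\fg=\bigoplus\fg^j$, where $\fg^j$ maps $H^{p,q}$ to $H^{p+j,q-j}$. One has $T_b\subseteq\fg^{-1}$, and the Killing form $\kappa$ identifies $\fg^1$ with the dual of $\fg^{-1}$. The connected subgroup $G_0\subseteq G$ with Lie algebra $\fg^0$ has finitely many orbits on $\fg^{1}$ and on $\fg^{-1}$ \cite{Vin}.

\begin{definition}\label{df:main}
With this notation:
\begin{enumerate}
\item The \emph{conormal space} of the IVHS is $N_b:=\{\phi\in\fg^1\mid\kappa(\phi,T_b)=0\}$.
\item For a subset $O\subseteq\fg$, let $\fa_O$ be the smallest ideal of $\fg$ that is defined over $\mQ$ and contains $O$. We write $d_O$ for the dimension of the projection of $T_b$ to $\fa_O$, for general $b$.
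\item $\mV$ has \emph{full monodromy} if $G=\Sp(H)$ or $G=\SO(H)$, and $\fg$ is simple.
\item An element $\xi\in T_b$ satisfies \emph{hard Lefschetz} if $\xi^{p-q}\colon H^{p,q}\to H^{q,p}$ is an isomorphism for all $p>q$.
\end{enumerate}
\end{definition}

On an orbit $O\subseteq \fg^1$, the space $N_b$ is cut out by $d_O$ linear equations. Our main result says that they never have an excess intersection.

\begin{theorem}\label{thm:main}
There is a dense Zariski open subset $B^\circ\subseteq B$ with the following property. For every $b\in B^\circ$ and every $G_0$-orbit $O\subseteq\fg^1$, the intersection $O\cap N_b$ is either empty or of pure codimension $d_O$ in $O$.

In particular, if $\fg$ is simple over $\mQ$, then every nonzero orbit that meets $N_b$ does so in pure codimension $d$.
\end{theorem}

\begin{remark}
In weight one with full monodromy, $\fg^1=\Sym^2H^{1,0}$ and the orbits are the sets of quadrics of a given rank. For the universal curve, $N_b$ is the space of quadrics containing the canonical curve. Theorem \ref{thm:main} then says that its rank strata have the expected dimension, which is known in this case \cite{Kad}. In higher weight $T_b$ is usually far from a general subspace of $\fg^{-1}$, because its elements commute. Its annihilator nevertheless meets the orbits as properly as a general subspace does.
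\end{remark}

The smallest orbits already give maximal rank statements in every weight.

\begin{theorem}\label{thm:ranks}
Suppose that $\mV$ has full monodromy. Let $b\in B$ and $\xi\in T_b$ be general.
\begin{enumerate}
\item The map $\xi\colon H^{p,q}\to H^{p-1,q+1}$ has rank at least $\min\{d,h^{p,q},h^{p-1,q+1}\}$.
\item If $n=2m+1$, the quadrics $Q(\lambda,\xi'\lambda)$, for $\xi'\in T_b$, cut out a subvariety of codimension $d$ in $\mP(H^{m+1,m})$. It is empty if $d\geq h^{m+1,m}$.
\item If $H=H^{2,0}\oplus H^{1,1}\oplus H^{0,2}$, with $h^{1,1}\geq h^{2,0}$ and $2d\geq\dim H-1$, then $\xi$ satisfies hard Lefschetz.
\end{enumerate}
\end{theorem}

For a very ample linear system of curves of genus $g$ on any surface $S$, it follows that $g-q(S)$ moduli force generically maximal infinitesimal variation in the sense of \cite{GT}. One modulus fewer does not (Corollary \ref{cor:curves} and Example \ref{ex:sharp}).

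For Calabi--Yau threefolds no hypothesis on the monodromy is needed. We say that $\mV$ is of \emph{complete Calabi--Yau type} if it has weight $3$ and Hodge numbers $(1,h,h,1)$ with $h\geq1$, and if $T_bH^{3,0}=H^{2,1}$ for general $b$. Every non-rigid projective Calabi--Yau threefold with $h^{1,0}=h^{2,0}=0$ belongs to such a family, by the Bogomolov--Tian--Todorov theorem. If $\Omega$ spans $H^{3,0}$, the \emph{Yukawa cubic} is the form $\xi\mapsto Q(\Omega,\xi^3\Omega)$ on $T_b$.

\begin{theorem}\label{thm:CY}
Let $\mV$ be of complete Calabi--Yau type and let $b\in B$ be general. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] The Yukawa cubic vanishes identically, and the Hodge bundle $F^2$ is flat.
\item[(b)] $H$ is an irreducible $\fg$-module, $\fg=\fg^{-1}\oplus\fg^0\oplus\fg^1$, and $T_b=\fg^{-1}$.
\item[(c)] $G=\Sp(H)$, and the Yukawa cubic is nonsingular.
\end{enumerate}
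In cases (b) and (c), a general $\xi\in T_b$ satisfies hard Lefschetz.
\end{theorem}

Cases (a) and (b) are the Hermitian variations, classified by Friedman and Laza \cite{FL}. Hard Lefschetz is well known near a maximally unipotent boundary point, where it follows from the limit mixed Hodge structure. Such points need not exist \cite{Roh}. Even when one exists, the limit cubic is often singular, so it does not give (c).

The main tool is the Ax--Schanuel theorem for periods \cite{BCFN,BT}. The idea of using Ax--Schanuel to bound the fibres of a transcendental map comes from work on the Betti map \cite{ACZ,Gao}. Related arguments have been applied to Hodge loci \cite{BKU,KU} and to the dimension of period images \cite{Khe}. We apply it to a map from the conormal variety of the period image to a nilpotent orbit, whose image is isotropic. This isotropy is modelled on the geometry of the Steinberg variety \cite[Chapter 3]{CG} and of Laumon's nilpotent cone \cite{Lau}. For Calabi--Yau threefolds it is close to the Legendrian property of Bryant and Griffiths \cite{BG}; see also \cite{LM}.

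Our results have two limitations. First, they concern a general point of $B$. We do not prove the conjectures of \cite{GT} and \cite{FP}, which concern every smooth member of a linear system. Second, they give maximal rank only when there are enough moduli. Some such hypothesis is necessary, as Example \ref{ex:sharp} and Remark \ref{rmk:pencil} show.

Section \ref{sect:orbits} constructs the isotropic varieties and proves Theorem \ref{thm:main}. Section \ref{sect:ranks} deduces Theorem \ref{thm:ranks}, treats curves in surfaces, and gives a version for abelian varieties with smaller monodromy. Section \ref{sect:CY} proves Theorem \ref{thm:CY}.

\section{Conormal spaces and nilpotent orbits}\label{sect:orbits}

Our statements are unchanged by a finite \'etale cover of $B$. We therefore assume that the monodromy group is contained in $G$. Parallel transport then identifies the ideals, and the adjoint orbits, of the Lie algebras $\fg_b$ at different points $b$. We drop the subscript when the point is fixed.

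\subsection{The monodromy algebra}

Recall that $b$ is \emph{Hodge generic} if every Hodge tensor at $b$ remains Hodge under parallel transport. The other points form a countable union of proper analytic subsets. We use the following standard facts \cite{Del71,Sch,And92}.
\begin{enumerate}
\item[(H1)] The flat bundle of $\mV$ has a canonical algebraic structure. The connection $\nabla$ and the Hodge filtration are algebraic for it.
\item[(H2)] The group $G$ is semisimple and defined over $\mQ$. At a Hodge generic point it is a normal subgroup of the Mumford--Tate group.
\item[(H3)] The algebra $\fg$ and its ideals defined over $\mQ$ are subvariations of $\End(\mV)$, and $T_b\subseteq\fg^{-1}$.
\end{enumerate}
The last inclusion follows from the theorem of the fixed part. Indeed, the $G$-invariant tensors form constant subvariations, so they are annihilated by $T_b$. Since $G$ is reductive, $\fg$ is the annihilator of these tensors.

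We put $F^k\fg=\bigoplus_{j\geq k}\fg^j$. Note that $\kappa(\fg^i,\fg^j)=0$ unless $i+j=0$. Every derivation of $\fg$ is inner, so there is a semisimple element $e\in\fg^0$ with $[e,x]=jx$ for all $x\in\fg^j$.

\subsection{Nilpotent orbits}

The algebra $\fg$ has finitely many nilpotent orbits $\caO$. The tangent space of $\caO$ at $\phi$ is $[\fg,\phi]$. It carries the Kirillov--Kostant--Souriau symplectic form
$$\omega_\phi([x,\phi],[y,\phi])=\kappa(\phi,[x,y]).$$
By the Jacobson--Morozov theorem there is $u\in\fg$ with $[u,\phi]=\phi$. For any such $u$, invariance of $\kappa$ gives $\kappa(\phi,x)=-\kappa(u,[x,\phi])$. Hence
\begin{equation}\label{eq:eta}
\eta_\phi([x,\phi]):=\kappa(\phi,x)=-\kappa(u,[x,\phi])
\end{equation}
is a well-defined $G$-invariant $1$-form on $\caO$. Its pull-back under the orbit map $a\mapsto a\cdot\phi$ is the form $\kappa(\phi,a^{-1}da)$ on $G$. The Maurer--Cartan equation therefore gives $d\eta=-\omega$.

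\begin{lemma}\label{lem:half}
Every $\phi\in\fg^1$ is nilpotent, and
$$\dim[\fg^0,\phi]+\dim[F^1\fg,\phi]=\tfrac12\dim (G\cdot\phi).$$
\end{lemma}
\begin{proof}
The element $\phi$ raises degrees, so it is nilpotent. Its centralizer $\fg_\phi$ is graded. The form $\kappa(\phi,[x,y])$ is nondegenerate on $\fg/\fg_\phi$, and it pairs degree $j$ with degree $-1-j$. Hence the degrees $j\geq0$ account for half of the dimension of $\fg/\fg_\phi\cong[\fg,\phi]$.
\end{proof}

\subsection{The conormal variety of a nilpotent orbit}

\begin{definition}\label{df:Y}
For a nilpotent orbit $\caO$, let $Y_\caO$ be the set of pairs $(b,\phi)$, with $b\in B$ and $\phi\in\fg_b$, such that
$$\phi\in\caO\cap F^1\fg_b,\qquad \phi\in[F^0\fg_b,\phi],\qquad \kappa(\phi,T_b)=0.$$
We denote by $\pi\colon Y_\caO\to B$ the projection.
\end{definition}

This is a constructible subset of the total space of the algebraic vector bundle $F^1\fg$. The condition $\phi\in\caO$ is constructible because the period torsor, recalled in the next subsection, is algebraic. The other conditions involve only the Hodge filtration and the algebraic map $\theta\colon T_B\to F^{-1}\fg/F^0\fg$.

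Let $Y\subseteq Y_\caO$ be a smooth locally closed subvariety. On a simply connected neighbourhood of any point of $Y$, parallel transport of $\phi$ to a fixed fibre defines a holomorphic map $\mu$ with values in $\caO$. Its differential is the covariant derivative of the tautological section $\phi$.

\begin{lemma}\label{lem:isotropic}
One has $\mu^*\omega=0$. In particular, $\mu$ has rank at most $\frac12\dim\caO$.
\end{lemma}
\begin{proof}
Let $w$ be a tangent vector to $Y$ at $(b,\phi)$, and put $\xi=\theta_{d\pi(w)}\in T_b$. The tautological section lies in $F^1\fg$, and the Higgs field of $\fg$ is the commutator with $\theta$. Hence
$$\nabla_w\phi\equiv[\xi,\phi]\mod F^1\fg.$$
By Definition \ref{df:Y} we can choose $u\in F^0\fg$ with $[u,\phi]=\phi$. Since $\kappa(F^0\fg,F^1\fg)=0$, formula \eqref{eq:eta} gives
$$(\mu^*\eta)(w)=-\kappa(u,\nabla_w\phi)=-\kappa(u,[\xi,\phi])=\kappa(\phi,\xi)=0.$$
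Thus $\mu^*\eta=0$, and so $\mu^*\omega=-d(\mu^*\eta)=0$.
\end{proof}

\subsection{The fibres of $\mu$}

Consider a polarized integral variation on a smooth irreducible variety $Z$ with base point $z_0$. Suppose that the Zariski closure $M$ of its monodromy group is connected. Let $\Sigma$ be the set of pairs $(z,f)$ in which $f\colon H_z\to H_{z_0}$ is parallel transport along a path. The \emph{period torsor} is $P=M\cdot\Sigma$. It is an algebraic $M$-torsor over $Z$ \cite[Lemma 2.7]{BT}. We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite[Theorem A]{BCFN}, \cite[Theorem 1.3]{BT}}]\label{thm:AS}
Let $W\subseteq P$ be a closed algebraic subset. Let $U\subseteq W\cap\Sigma$ be a connected complex submanifold whose projection to $Z$ is Zariski dense. Then $\dim W\geq\dim U+\dim M$.
\end{theorem}

The following estimate is the key step.

\begin{proposition}\label{prop:bound}
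Let $Y\subseteq Y_\caO$ be a smooth irreducible locally closed subvariety that dominates $B$. Then
$$\dim Y-\dim B\leq\tfrac12\dim\caO-d_\caO.$$
\end{proposition}
\begin{proof}
Choose $y=(b,\phi)\in Y$ such that $b$ is Hodge generic, $\mu$ has maximal rank at $y$, and the map $T_{B,b}\to\fa_\caO$ induced by $\theta$ has rank $d_\caO$. This is possible because $Y$ dominates $B$.

Let $U$ be a small connected neighbourhood of $y$ in the fibre of $\mu$, on which the last two conditions still hold. It is a manifold with tangent space $\ker d\mu$. The restriction $\pi|_U$ is an immersion, because $(\pi,\mu)$ is one. By Lemma \ref{lem:isotropic} we have $\dim U\geq\dim Y-\frac12\dim\caO$. It therefore suffices to prove
\begin{equation}\label{eq:fibre}
\dim U\leq\dim B-d_\caO.
\end{equation}

Let $Z$ be the smooth locus of the Zariski closure of $U$ in $Y$. It is irreducible. A very general point of $U$ lies in $Z$ and has Hodge generic image in $B$. After moving $y$ inside $U$ and shrinking $U$, we may assume that $U\subseteq Z$. Note that $U$ is still Zariski dense in $Z$.

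Pull $\mV$ back to $Z$, take $y$ as base point, and let $M\subseteq G$ be the connected algebraic monodromy group. The point $y$ is Hodge generic for the pull-back as well. By (H2), $M$ is normal in the Mumford--Tate group at $b$, which contains $G$. Hence its Lie algebra $\fm$ is an ideal of $\fg$ defined over $\mQ$. Write $\fg=\fm\oplus\fm'$, where $\fm'$ is the complementary ideal. Then $\caO$ is the product of an orbit in $\fm$ and an orbit in $\fm'$. In particular, $M\cdot\phi$ is a symplectic submanifold of $\caO$.

We claim that $M\cdot\phi$ is a point. Replace $Z$ by a connected finite \'etale cover, and $U$ by a lift, so that the monodromy lies in $M$. Let $\phi_z$ be the tautological element at $z\in Z$, and set
$$W=\{(z,f)\in P\mid f\phi_zf^{-1}=\phi\}.$$
Each nonempty fibre of $W\to Z$ is a torsor under the stabilizer $M_\phi$. Hence $\dim W\leq\dim Z+\dim M_\phi$. Since $\mu$ is constant on $U$, parallel transport lifts $U$ to $W\cap\Sigma$. Theorem \ref{thm:AS} gives
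\begin{equation}\label{eq:lower}
\dim Z-\dim U\geq\dim M-\dim M_\phi=\dim (M\cdot\phi).
\end{equation}

On the other hand, the image of $W$ in $Z$ is constructible and contains $U$. It therefore contains a dense Zariski open subset $Z'$. At the points of $Z'$ near $y$, the map $\mu$ takes values in $M\cdot\phi$. This manifold is symplectic, so Lemma \ref{lem:isotropic} shows that $\mu|_Z$ has rank at most $\frac12\dim(M\cdot\phi)$ at these points. By semicontinuity the same bound holds at $y$. The kernel of $d(\mu|_Z)$ at $y$ is $T_{U,y}$, so
\begin{equation}\label{eq:upper}
\dim Z-\dim U\leq\tfrac12\dim (M\cdot\phi).
\end{equation}
Comparing \eqref{eq:lower} and \eqref{eq:upper} proves the claim.

It follows that $\phi\in\fm'$, and hence $\fa_\caO\subseteq\fm'$. By (H3) applied on $Z$, the Higgs field maps $T_{Z,y}$ into $\fm$. Therefore $d\pi(T_{U,y})$ lies in the kernel of $T_{B,b}\to\fa_\caO$. This proves \eqref{eq:fibre}.
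\end{proof}

\subsection{Transversality}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are finitely many sets $Y_\caO$, and each is a finite union of smooth irreducible locally closed subvarieties. By Proposition \ref{prop:bound}, there is a dense Zariski open subset $B^\circ$ such that the fibres satisfy
\begin{equation}\label{eq:Yb}
\dim Y_{\caO,b}\leq\tfrac12\dim\caO-d_\caO
\end{equation}
for all $b\in B^\circ$ and all $\caO$ with $Y_{\caO,b}\neq\emptyset$.

Fix $b\in B^\circ$, a $G_0$-orbit $O\subseteq\fg^1$, and an irreducible component $X$ of $O\cap N_b$. Let $\caO$ be the nilpotent orbit containing $O$. Then $\fa_\caO=\fa_O$, so $d_\caO=d_O$.

Consider the unipotent group $E=\exp(F^1\fg)$. For $\phi\in X$ and $a\in E$ we have $a\cdot\phi\in\phi+F^2\fg$, and hence $\kappa(a\cdot\phi,T_b)=0$. We also have $[a\cdot e,a\cdot\phi]=a\cdot\phi$, with $a\cdot e\in F^0\fg$. Thus $E\cdot X\subseteq Y_{\caO,b}$.

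The projection $F^1\fg\to\fg^1$ maps $E\cdot X$ onto $X$, and its fibre over $\phi$ is $E\cdot\phi$. By Lemma \ref{lem:half}, this fibre has dimension
$$\dim[F^1\fg,\phi]=\tfrac12\dim\caO-\dim O.$$
Now \eqref{eq:Yb} gives $\dim X\leq\dim O-d_O$. The opposite inequality holds because $O\cap N_b$ is defined in $O$ by at most $d_O$ equations.
\end{proof}

\section{IVHS of maximal rank}\label{sect:ranks}

We now apply Theorem \ref{thm:main} to small orbits. Throughout this section we fix a general $b\in B^\circ$ and write $T=T_b$.

Suppose first that $\mV$ has full monodromy. For $\lambda,\nu\in H$, define $\lambda*\nu\in\fg$ by
$$(\lambda*\nu)(x)=Q(\nu,x)\lambda-(-1)^nQ(\lambda,x)\nu.$$
This identifies $\fg$ with $\Sym^2H$ for odd $n$, and with $\bigwedge^2H$ for even $n$. For $\xi\in\fg$ one has $\tr(\xi\circ(\lambda*\nu))=2Q(\nu,\xi\lambda)$. Since $\fg$ is simple, the trace form is a nonzero multiple of $\kappa$.

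\begin{lemma}\label{lem:strata}
Put $h=h^{p,q}$ and $h'=h^{p-1,q+1}$. For every $\rho<h'$, the set
$$\Lambda_\rho=\{\lambda\in H^{p,q}\setminus\{0\}\mid\dim T\lambda=\rho\}$$
is empty or has dimension at most $h-d+\rho$.
\end{lemma}
\begin{proof}
The space $H^{q+1,p-1}$ is dual to $H^{p-1,q+1}$ under $Q$. For nonzero $\lambda\in H^{p,q}$ and $\nu\in H^{q+1,p-1}$, the element $\lambda*\nu$ is nonzero and lies in $\fg^1$. It lies in $N_b$ if and only if $Q(\nu,T\lambda)=0$.

The map $(\lambda,\nu)\mapsto\lambda*\nu$ has one-dimensional fibres. Its image is a finite union of $G_0$-orbits, each of dimension at most $h+h'-1$. By Theorem \ref{thm:main}, the pairs with $Q(\nu,T\lambda)=0$ form a set of dimension at most $h+h'-d$. Those with $\lambda\in\Lambda_\rho$ form a set of dimension $\dim\Lambda_\rho+h'-\rho$, because $h'-\rho>0$. The bound follows.
\end{proof}

The next proof differentiates a kernel vector, as in \cite[Lemma 2.4]{FP} and \cite[Section 3]{GT}.

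\begin{proof}[Proof of Theorem \ref{thm:ranks}]
(1) We keep the notation $h,h'$. Suppose that the general rank $r$ is smaller than both $h$ and $h'$. Let $\Gamma$ be the set of pairs $(\xi,\lambda)$ such that $\xi\in T$ has rank $r$ on $H^{p,q}$ and $\lambda\neq0$ lies in its kernel. It is irreducible of dimension $d+h-r$.

Take $(\xi,\lambda)\in\Gamma$ and $\xi'\in T$. Extend $\lambda$ to a holomorphic family $\lambda_t$ with $(\xi+t\xi')\lambda_t=0$. Differentiating at $t=0$ gives $\xi'\lambda\in\xi H^{p,q}$. Thus $\dim T\lambda\leq r<h'$.

Let $\rho$ be the general value of $\dim T\lambda$ on $\Gamma$. A dense open subset of $\Gamma$ maps to $\Lambda_\rho$, with fibres of dimension at most $d-\rho$. Lemma \ref{lem:strata} gives
$$d+h-r\leq(h-d+\rho)+(d-\rho)=h,$$
that is, $r\geq d$.

(2) The elements $\lambda*\lambda$ with $0\neq\lambda\in H^{m+1,m}$ form one $G_0$-orbit, of dimension $h^{m+1,m}$. Such an element lies in $N_b$ exactly when $Q(\lambda,T\lambda)=0$. By Theorem \ref{thm:main}, the set of these $\lambda$ is empty or has codimension $d$. It is stable under scaling and is defined by $d$ quadrics. Hence it is empty if and only if $d\geq h^{m+1,m}$.

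(3) Put $h=h^{2,0}$ and $h'=h^{1,1}$. Suppose that $\xi^2$ has a kernel on $H^{2,0}$ for general $\xi$. Let $\Gamma$ be the set of pairs $(\xi,\lambda)$ such that $\xi^2$ has maximal rank on $H^{2,0}$ and $\lambda\neq0$ lies in its kernel. It is irreducible of dimension at least $d+1$.

Take $(\xi,\lambda)\in\Gamma$ and $\xi'\in T$. Put $\xi_t=\xi+t\xi'$, and extend $\lambda$ to $\lambda_t\in\ker\xi_t^2$. Then $Q(\xi_t\lambda_t,\xi_t\lambda_t)=0$. Differentiating, and using $\xi^2\lambda=0$, we find $Q(\xi\lambda,\xi'\lambda)=0$. So $\xi\lambda$ lies in the orthogonal complement of $T\lambda$ in $H^{1,1}$.

Let $\rho$ be the general value of $\dim T\lambda$ on $\Gamma$, and let $s\geq1$ be the dimension of the image of $\Gamma$ in $H^{2,0}$. By the previous paragraph, a general fibre over this image has dimension at most $(d-\rho)+(h'-\rho)$. Hence
$$s\geq 1+2\rho-h'.$$
Since $s\leq h\leq h'$, this forces $\rho<h'$. Lemma \ref{lem:strata} then gives $\rho\geq s+d-h$. Combining the two inequalities, we obtain
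$$2d\leq 2h+h'-1-s\leq\dim H-2,$$
contrary to the hypothesis.
\end{proof}

We return to the setting of \cite{GT}. There a line bundle $L$ on a surface $S$ is said to have \emph{generically maximal infinitesimal variation} if, for general $C\in|L|$, the Kodaira--Spencer class $\xi_\tau$ of some $\tau\in H^0(S,L)$ has rank $g-q(S)$ on $H^{1,0}(C)$.

\begin{corollary}\label{cor:curves}
Let $L$ be a very ample line bundle on a smooth projective surface $S$, whose smooth members have genus $g\geq2$. Let $d$ be the dimension of the image of $|L|\dashrightarrow\caM_g$. For general $C\in|L|$ and $\tau\in H^0(S,L)$,
$$\rk\left(\xi_\tau\colon H^{1,0}(C)\to H^{0,1}(C)\right)\geq\min\{d,\,g-q(S)\}.$$
In particular, $L$ has generically maximal infinitesimal variation if $d\geq g-q(S)$.
\end{corollary}
\begin{proof}
We may assume $g>q(S)$. The variation $H^1(C,\mQ)$ is the direct sum of the constant part $H^1(S,\mQ)$ and the vanishing cohomology. The latter has $h^{1,0}=g-q(S)$, and it has full monodromy \cite[\S5]{Del74}. By the Torelli theorem it has $d$ moduli. Now apply Theorem \ref{thm:ranks}(1).
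\end{proof}

\begin{example}\label{ex:sharp}
The hypothesis $d\geq g-q(S)$ cannot be weakened. Let $D$ be a smooth plane quartic, and put $S=D\times\mP^1$ and $L=K_D\boxtimes\caO_{\mP^1}(2)$. A general member
$$C=\{a_0x^2+2a_1xy+a_2y^2=0\},\qquad a_i\in H^0(K_D),$$
is the double cover $w^2=\delta$ of $D$, where $\delta=a_1^2-a_0a_2$. It has $g=9$, so $g-q(S)=6$.

By Noether's theorem, $\delta$ is a general element of the six-dimensional space $H^0(K_D^2)=\Sym^2H^0(K_D)$. A given curve admits only finitely many double covers of $D$, so $d=5$.

The tautological $1$-form $w$ on $C$ is anti-invariant, so it does not come from $S$. Its derivative in a direction $\delta'$ is $\delta'/2w$, which is holomorphic. Hence every $\xi_\tau$ annihilates $w$, and the general rank is exactly $5$.
\end{example}

\begin{remark}\label{rmk:pencil}
Full monodromy alone does not imply maximal rank, in contrast with the statement in the preprint \cite{And16}. Let $f$ be a squarefree polynomial of degree $2g$. The pencil $y^2=f(x)(x-t)$ has full monodromy. For $\deg p\leq g-2$, the holomorphic form $(x-t)p(x)\,dx/y$ has the holomorphic derivative $-p(x)\,dx/2y$. So the Higgs field has rank one. See \cite{GT21} for other families with large kernels.
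\end{remark}

Theorem \ref{thm:main} also applies to abelian varieties with endomorphisms or other Hodge classes. For these, the natural benchmark is a general element of $\fg^{-1}$. This is a general tangent vector to the smallest weakly special subvariety containing the family.

\begin{corollary}\label{cor:abelian}
Suppose that $H=H^{1,0}\oplus H^{0,1}$ and that $\fg$ is simple over $\mQ$. Let $h^\vee$ be the dual Coxeter number of its complex simple factors. If $d\geq h^\vee-1$, then a general $\xi\in T$ lies in the open $G_0$-orbit of $\fg^{-1}$. In particular, it has the same rank as a general element of $\fg^{-1}$.
\end{corollary}
\begin{proof}
Some $G_0$-orbit meets $T$ in a dense open subset. For $\xi$ in this subset we have $T\subseteq[\fg^0,\xi]$. By invariance of $\kappa$, every $\phi\in\fg^1$ that commutes with $\xi$ lies in $N_b$.

Here $\fg=\fg^{-1}\oplus\fg^0\oplus\fg^1$. By \cite{RRS}, there are strongly orthogonal long roots $\beta_1,\dots,\beta_r$ of $\fg^1$ such that each $G_0$-orbit in $\fg^{-1}$ contains a sum of root vectors $\sum_{j\in J}x_{-\beta_j}$. The open orbit corresponds to $J=\{1,\dots,r\}$. If $j\notin J$, then $x_{\beta_j}$ commutes with this sum.

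So if the orbit of $\xi$ is not open, then $N_b$ meets the orbit $O$ of a long root vector. The corresponding nilpotent orbit has dimension $2h^\vee-2$ \cite{Wan}, and hence $\dim O=h^\vee-1$ by Lemma \ref{lem:half}. The set $O\cap N_b$ is stable under scaling, so it has positive dimension. Theorem \ref{thm:main} gives $d\leq h^\vee-2$, a contradiction.
\end{proof}

\section{Calabi--Yau threefolds}\label{sect:CY}

Let $\mV$ be of complete Calabi--Yau type. Fix a general $b\in B^\circ$, write $T=T_b$, and let $\Omega$ span $H^{3,0}$.

\begin{lemma}\label{lem:cyclic}
If $x\in\fg^{-1}$ commutes with $T$ and $x\Omega=0$, then $x=0$. In particular, $\xi\mapsto\xi\Omega$ is an isomorphism $T\to H^{2,1}$, and $d=h$.
\end{lemma}
\begin{proof}
We have $xH^{2,1}=xT\Omega=Tx\Omega=0$. Moreover $Q(xH^{1,2},\Omega)=-Q(H^{1,2},x\Omega)=0$, so $xH^{1,2}=0$.
\end{proof}

The symmetric trilinear form associated with the Yukawa cubic is
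$$Q(\Omega,\xi_1\xi_2\xi_3\Omega)=-Q(\xi_1\Omega,\xi_2\xi_3\Omega).$$
Hence $\xi$ is a singular point of the cubic if and only if $\lambda=\xi\Omega$ satisfies $Q(\lambda,T\lambda)=0$. This is the condition controlled by Theorem \ref{thm:ranks}(2). It remains to understand the possible monodromy algebras.

\begin{proposition}\label{prop:monodromy}
If the $\fg$-module $H$ is reducible, then $TH^{2,1}=0$. If it is irreducible, then either $\fg=\mathfrak{sp}(H)$, or $\fg=\fg^{-1}\oplus\fg^0\oplus\fg^1$ and $T=\fg^{-1}$.
\end{proposition}
\begin{proof}
Let $\epsilon\in\End(H)$ act on $H^{p,q}$ by $(p-q)/2$. Then $\epsilon-e$ is semisimple and commutes with $\fg$. Every submodule of one of its eigenspaces is stable under $\epsilon$, and so is graded. Thus $H$ is a direct sum of graded irreducible submodules.

Since $h^{3,0}=1$, one of these submodules, say $H'$, contains $\Omega$. It then contains $F^2=\mC\Omega\oplus T\Omega$. The conjugate $\overline{H'}$ is also an irreducible submodule, and $H'+\overline{H'}=H$. If $H$ is reducible, this sum is direct. Then $H'=F^2$ by a dimension count, and $TH^{2,1}\subseteq H'\cap H^{1,2}=0$.

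Suppose now that $H$ is irreducible. Let $A\subseteq H$ be the orthogonal complement of $\fg\Omega$. It is graded. It is also stable under $F^1\fg$, because $F^1\fg$ annihilates $\Omega$ and therefore preserves $\fg\Omega$.

If $A=0$, then $G\cdot\Omega$ is dense in $H$ and $\fg^{-3}\neq0$. Hence $\fg^3\neq0$. The part of degree $3$ of $\mathfrak{sp}(H)$ is spanned by $\Omega*\Omega$, so this element lies in $\fg$. Therefore $\fg$ contains $v*v$ for all $v\in G\cdot\Omega$, and hence for all $v\in H$. This means that $\fg=\mathfrak{sp}(H)$.

If $A\neq0$, take a nonzero $v\in A\cap H^{p,3-p}$ with $p$ maximal. It is annihilated by $F^1\fg$. By the Poincar\'e--Birkhoff--Witt theorem, the submodule it generates lies in $\bigoplus_{p'\leq p}H^{p',3-p'}$. Irreducibility forces $p=3$. Thus $Q(\fg\Omega,\Omega)=0$, which gives $\fg^{-3}=0$. For $x\in\fg^{-2}$ and $\xi\in T$ it also gives
$$0=Q([x,\xi]\Omega,\Omega)=2Q(x\Omega,\xi\Omega).$$
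Since $T\Omega=H^{2,1}$, we get $x\Omega=0$. Then $Q(xH^{2,1},\Omega)=0$ as well, so $x=0$.

Hence $\fg=\fg^{-1}\oplus\fg^0\oplus\fg^1$, and $\fg^{-1}$ is abelian. By Lemma \ref{lem:cyclic} it has dimension at most $h$, so it equals $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
Suppose that $H$ is reducible. Then Proposition \ref{prop:monodromy} gives $T_bH^{2,1}=0$ at every general point, and hence at every point. This is case (a).

Suppose that $\fg=\mathfrak{sp}(H)$. Since $d=h$, Theorem \ref{thm:ranks}(2) shows that no nonzero $\lambda\in H^{2,1}$ satisfies $Q(\lambda,T\lambda)=0$. So the cubic is nonsingular, and we are in case (c). In particular $\xi^3\Omega\neq0$ for general $\xi$. By Theorem \ref{thm:ranks}(1), a general $\xi$ is also an isomorphism $H^{2,1}\to H^{1,2}$.

Otherwise we are in case (b). By irreducibility $H=\bigoplus_jT^j\Omega$, so the cubic is nonzero. Take $\xi\in T$ with $\xi^3\Omega\neq0$. By the graded Jacobson--Morozov theorem there are $\phi\in\fg^1$ and $s=[\phi,\xi]\in\fg^0$ such that $[s,\phi]=2\phi$ and $[s,\xi]=-2\xi$. We compute the weights of $s$.

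The vector $\Omega$ is a highest weight vector with $\xi^3\Omega\neq0=\xi^4\Omega$. It therefore has weight $3$, and $H^{0,3}$ has weight $-3$. The space $T=\fg^{-1}$ is annihilated by $\operatorname{ad}\xi$ and by $(\operatorname{ad}\phi)^3$, so its weights lie in $\{0,-1,-2\}$. Hence the weights of $H^{2,1}=T\Omega$ are at least $1$, and those of $H^{1,2}=T^2\Omega$ are at least $-1$.

These two spaces are dual to each other. They must therefore be exactly the weight spaces of $H$ for the weights $1$ and $-1$. By the representation theory of $\mathfrak{sl}_2$, the map $\xi\colon H^{2,1}\to H^{1,2}$ is an isomorphism.

Finally, the three cases exclude each other. The cubic is nonzero in (b) and (c), and $\fg^3$ vanishes in (b) but not in (c).
\end{proof}

\begin{example}
The family of smooth quintic threefolds has full monodromy \cite[\S5]{Del74}. In terms of the Jacobian ideal $J$ of a general quintic, case (c) says that every form $\alpha$ of degree $5$ with $\alpha^2\in J$ already lies in $J$. This fails for the Fermat quintic, as $\alpha=x_0^3x_1^2$ shows. So the restriction to general points in Theorems \ref{thm:main} and \ref{thm:CY} is necessary.
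\end{example}

\end{document}
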